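\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\nm}[1]{\left\Vert#1\right\Vert}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dm}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
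\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Large-amplitude viscous surface waves]{Global Wellposedness of Large-Amplitude\\
Viscous Surface Waves and Huppert's Spreading Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30, 35R35, 76D03, 76D08, 35K65}

\begin{abstract}
We study a viscous incompressible fluid in two or three dimensions which lies on a flat
no-slip plane and has a free upper surface, subject to gravity and surface tension. The
existing global theory of the initial value problem concerns small perturbations of a flat
layer. We prove global wellposedness for slowly varying data of arbitrary amplitude, and we
show that the depth follows a porous medium equation uniformly for all time. Two classes of
data are treated. In the first, the depth lies between two arbitrary positive constants and
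need not have a limit at infinity; this includes viscous dam breaks. In the second, the fluid
has finite volume and its depth has a slowly decaying algebraic tail. The solution then
converges to the self-similar source solution, whose radius grows like $t^{1/5}$ in two
dimensions and like $t^{1/8}$ in three. For these data we thus derive Huppert's law for
viscous gravity currents from the Navier--Stokes equations. The proof has three parts: (1) a
local estimate that is uniform as the depth tends to zero; (2) a comparison principle for a
time average of the depth; (3) a covering of space-time by cells that adapt to the solution.\\
\textbf{Keywords:} free surface, large amplitude, viscous gravity current, porous medium equation
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem Presentation}

Let $d\in\{1,2\}$. The fluid occupies
\[
\Omega(t)=\{(x,z)\in\R^d\times\R:\ 0<z<h(x,t)\}.
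\]
We write $D$ for the horizontal gradient, $\Delta_x=D\cdot D$, and $u=(u',u_{d+1})$ for the
velocity. Density, viscosity and gravity are normalized to $1$, and the hydrostatic part is
removed from the pressure $p$. The equations are
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
\p_tu+u\cdot\nabla u+\nabla p=\Delta u,\quad \nabla\cdot u=0&\text{in }\Omega(t),\\[2pt]
(pI-\dm u)\mathcal N=\Big(h-\sigma D\cdot\dfrac{Dh}{\sqrt{1+|Dh|^2}}\Big)\mathcal N&\text{on }\{z=h\},\\[8pt]
\p_th=u\cdot\mathcal N&\text{on }\{z=h\},\\
u=0&\text{on }\{z=0\},\\
(u,h)=(u_0,h_0)&\text{at }t=0.
\end{array}
\right.
\end{equation}
Here $\mathcal N=(-Dh,1)$ and $\dm u=\nabla u+\nabla u^T$. The surface tension $\sigma>0$ is
arbitrary and fixed.

Lubrication theory predicts that a slowly varying layer carries the flux $-\frac13h^3Dh$. Its
depth should then obey the porous medium equation
\begin{equation}\label{PME}
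\p_t\bar h=\tfrac1{12}\Delta_x\bar h^4 .
\end{equation}
The source solution of \eqref{PME} with volume $V$ is
\begin{equation}\label{source}
\cS_V(x,t)=\Big(\frac{9\beta}{2t}\Big)^{1/3}\big(x_N(t)^2-|x|^2\big)_+^{1/3},\qquad
x_N(t)=c_d\Big(\frac{V^3t}{3}\Big)^{\beta},\qquad \beta=\frac1{3d+2},
\end{equation}
where $c_1\approx0.931$ and $c_2\approx0.894$ are fixed by $\int\cS_V=V$. Huppert's law
\cite{Hu} says that a finite volume of viscous fluid released on a plane spreads according to
\eqref{source}. We ask whether \eqref{NS} has global solutions far from any flat state, and
whether they behave as predicted.

\subsection{Previous Results}

Local wellposedness in a layer goes back to Beale \cite{B1}. Without surface tension, Guo and
Tice \cite{GT1,GT2} developed an energy method in flattened coordinates and obtained global
existence and decay for small data. Wu \cite{Wu}, whose paper is our starting point, extended
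their local theory to data of any size. He also shortened the global argument, which still
needs small data. Wang \cite{Wa} later removed its low-frequency hypothesis. With surface
tension, small data give global solutions by Beale \cite{B2}, and their decay was determined by
Beale and Nishida \cite{BN}. See Saito and Shibata \cite{SS} for infinite depth.

In all of these global theorems the surface stays close to a horizontal plane. Some restriction
on large data must be expected, since a viscous free surface can intersect itself in finite time
\cite{CCFGG}. The large global solutions that we know of are traveling waves, sustained by an
external force \cite{BaN} or by an incline \cite{ST}, and their perturbations.

Lubrication models have been justified in the limit of vanishing aspect ratio by G\"unther and
Prokert \cite{GP} for Stokes flow with surface tension, and by Ueno and Iguchi \cite{UI} for
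small perturbations of flow down an incline. Results for Darcy flow include \cite{GO,KM,BG}.
Huppert \cite{Hu} derived \eqref{source} within lubrication theory and tested it by experiment.
Convergence to \eqref{source} for the model \eqref{PME} is due to Friedman and Kamin \cite{FK},
and Gnann and Ibrahim \cite{GI} treat a thin-film model with gravity. We know of no earlier
proof of the law for the Navier--Stokes or the Stokes equations.

\subsection{Geometric Formulation}

Put $\Psi=\int_0^zu'\,dz$, so that $u=(\p_z\Psi,-D\cdot\Psi)$. Fix $0\le\rho\in C_c^\infty(B_1)$
with $\int\rho=1$. We flatten the domain by a regularizing map, in the spirit of \cite{B2}:
\begin{equation}\label{flat}
z=Z(x,y,t)=y\int\rho(x')\,h(x-(1-y)x',t)\,dx',\qquad 0<y<1 .
\end{equation}
Our unknown is $U=(h,\psi)$, where $\psi(x,y,t)=\Psi(x,Z,t)$. It satisfies $\psi=\p_y\psi=0$ at
$y=0$, and $q=\psi|_{y=1}$ is the horizontal flux.

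We use many systems of units. Given a depth $a$ and a length $\ell$, set
\[
\tau=\ell^2/a^3,\qquad \e=a/\ell,\qquad \mu=1/\ell,\qquad \nu=a^5/\ell^2 .
\]
In the \emph{units} $(a,\ell)$ we measure $x$ by $\ell$, $t$ by $\tau$, $h$ and $Z$ by $a$, $u$ by
$a^3/\ell$, and $\psi$ by $a^4/\ell$. We keep the same letters, write $h=1+\eta$, and identify $U$
with $(\eta,\psi)$. The shift in \eqref{flat} becomes $\mu(1-y)x'$. Define $J=\p_yZ$,
$\nabla_\e=(\e D,\p_y)$, and
\[
v[\psi]=(\p_y\psi,-\e D\cdot\psi),\qquad
M=\begin{pmatrix}J^{-1}I&0\\ \e J^{-1}DZ^T&1\end{pmatrix},\qquad
\nabla_\cA=\big(\e D-\e J^{-1}DZ\,\p_y,\ J^{-1}\p_y\big).
\]
The velocity is $u=Mv[\psi]$. Let $\dm_\e$ and $\dm_\cA$ be the symmetric gradients built from
$\nabla_\e$ and $\nabla_\cA$.

A \emph{test function} is a $\varphi\in C_c^\infty(\R^d\times[0,1]\times\R;\R^d)$ with
$\varphi=\p_y\varphi=0$ at $y=0$. We always write $w=v[\varphi]$. The field $Mw$ is solenoidal in
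$\Omega(t)$, and $Mw\cdot\mathcal N$ is a multiple of $-D\cdot\varphi|_{y=1}$. Testing \eqref{NS}
with $Mw$ removes the pressure and gives $\cF(U)=0$ for $t>0$, where $\cF=(\cF_1,\cF_2)$ and
\begin{equation}\label{F}
\begin{aligned}
\cF_1(U)[\varphi]={}&-\nu\iiint u\cdot\p_t(JMw)
+\iiint\Big(\frac\nu\e J\,u\cdot\nabla_\cA u-\nu\,\p_tZ\,\p_yu\Big)\cdot Mw\\
&+\frac12\iiint J\,\dm_\cA u:\dm_\cA(Mw)
+\iint D\Big(\eta-\sigma\mu^2D\cdot\frac{D\eta}{\sqrt{1+\e^2|D\eta|^2}}\Big)\cdot\varphi|_{y=1},\\
\cF_2(U)={}&\p_t\eta+D\cdot q .
\end{aligned}
\end{equation}
A change of units multiplies each component of $\cF$ by a constant. The value of $\cF(U)$ near
$(x,t)$ depends only on $U$ at nearby times and within horizontal distance $\mu$.

Let $U_0$ be the time-independent state given by $(u_0,h_0)$. A \emph{solution} on $\{t<T\}$ is a
pair $U$ with $h>0$ and $J>0$ such that
\begin{equation}\label{sol}
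U=U_0\ \text{ for }t<0,\qquad \cF(U)=F_0:=\one_{t<0}\,\cF(U_0)\ \text{ on }\{t<T\}.
\end{equation}

\subsection{Main Theorem}

We assume $\nabla\cdot u_0=0$ and $u_0|_{z=0}=0$. No other compatibility condition is needed. We
say that \eqref{NS} is \emph{globally wellposed} for given data if it has a solution for all
$t\ge0$ with these properties:
\begin{itemize}
\item $u$ and $h$ are continuous up to $t=0$;
\item $\p_tu$, $\nabla^2u$ and $\nabla p$ are locally in $L^2$, up to the boundary, for $t>0$;
\item it is the only solution of finite norm in the sense of Definition \ref{finite}.
\end{itemize}
We denote by $\bar h$ the bounded solution of \eqref{PME} with initial value $h_0$.

\begin{theorem}[layers of arbitrary amplitude]\label{T1}
For every $A\ge1$ there are $L_*$ and $C$, depending only on $A$ and $\sigma$, with the following
property. Suppose that $L\ge L_*$ and
\[
A^{-1}\le h_0\le A,\qquad |D^ih_0|\le AL^{-i}\quad(i\le9),\qquad
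|D^i\p_z^ju_0'|\le AL^{-1-i}\quad(i+j\le8).
\]
Then \eqref{NS} is globally wellposed. For all $t\ge0$, $1\le i\le4$ and $\iota>0$,
\begin{equation}\label{decay}
\nm{h(t)-\bar h(t)}_{L^\infty}\le CL^{-1/4},\qquad
\nm{D^ih(t)}_{L^\infty}\le C(L^2+t)^{-i/2},\qquad
\nm{u(t)}_{L^\infty}\le C_\iota(L^2+t)^{-1/2+\iota}.
\end{equation}
Suppose also that $h_0(\lambda\,\cdot)\rightharpoonup\Theta$ weakly-$*$ in $L^\infty$ as
$\lambda\to\infty$. Then $h(\sqrt t\,x,t)\to\bar h_\Theta(x,1)$ locally uniformly as $t\to\infty$,
where $\bar h_\Theta$ is the self-similar solution of \eqref{PME} with initial value $\Theta$.
\end{theorem}

\begin{remark}
The derivative hypotheses hold if $\nm{Dh_0}_{C^8}+\nm{u_0}_{C^8}\le L^{-9}$. By interpolation, in
any bounded set of $C^{10}$ data with depth bounded below, it suffices that the slope and the
velocity be small in $L^\infty$. The amplitude need not be small, and the data need not decay.
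The last statement covers periodic and localized data, for which $\Theta$ is constant, and dam
breaks between any two positive depths, for which $\Theta$ is a step.
\end{remark}

\begin{theorem}[Huppert's law]\label{T2}
There is $\kappa>0$, depending only on $d$, such that for every $A\ge1$ there are $L_*$ and $C$,
depending only on $A$ and $\sigma$, with the following property. Suppose that $L\ge L_*$ and
\begin{gather*}
A^{-1}(1+|x|/L)^{-d-\kappa}\le h_0\le A(1+|x|/L)^{-d},\qquad V:=\int_{\R^d}h_0\le AL^d,\\
|D^ih_0|\le Ah_0(L+|x|)^{-i}\quad(i\le9),\qquad
|D^i\p_z^ju_0'|\le Ah_0^{3-j}(L+|x|)^{-1-i}\quad(i+j\le8).
\end{gather*}
Then \eqref{NS} is globally wellposed, and $\int h(t)=V$. There are functions $s_\pm$ with
$|s_\pm(t)-t|\le CL^{-1/4}t$ such that
\begin{equation}\label{sandwich}
(1-CL^{-1/4})\,\bar h(x,s_-(t))\le h(x,t)\le(1+CL^{-1/4})\,\bar h(x,s_+(t))\qquad(t\ge0).
\end{equation}
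Moreover
\begin{equation}\label{huppert}
\lim_{t\to\infty}\Big(t^{\frac d{3d+2}}\nm{h(t)-\cS_V(t)}_{L^\infty}+\nm{h(t)-\cS_V(t)}_{L^1}\Big)=0 .
\end{equation}
\end{theorem}

\begin{remark}
For example, let $u_0=0$ and $h_0(x)=G(x/L)+\delta\br{x/L}^{-d-\kappa}$, where
$0\le G\in C_c^\infty$ and $\delta>0$ are arbitrary and $L$ is large. The limit \eqref{huppert}
concerns one fixed solution of \eqref{NS}. The limiting shape depends only on the volume, and in
particular not on $\sigma$.
\end{remark}

\begin{remark}
The theorems have two limitations. First, some film ahead of the current is needed, because
no-slip prevents the contact line of a Lipschitz flow from moving (compare \cite{HS}). Our
exponent $\kappa$ is small, however, and we do not treat faster tails. Second, $\sigma>0$ is used
to control short waves, and $L_*$ depends on $\sigma$. We claim nothing for $\sigma=0$, the case
studied in \cite{Wu}.
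\end{remark}

\subsection{Convention and Terminology}

\begin{enumerate}
\item The constants $c$, $C$, and those implied by $\ls$ and $O(\cdot)$, depend only on $d$,
$\sigma$ and the bounds $a_*$, $A$. Dependence on the parameters $K$, $r$, $T$ is shown by a
subscript, and $C_r$ may also depend on $K$.
\item $H^k$ is the Sobolev space in $x\in\R^d$. The variable dual to $x$ is $\xi$, and
$\br\xi=(1+|\xi|^2)^{1/2}$. A symbol and its Fourier multiplier have the same name.
\item $\delta_sf=f(\cdot+s)-f$ denotes a difference in time.
\end{enumerate}

\subsection{Structure of This Paper}

Section 2 studies a layer whose depth is close to a constant $a$ over a length $\ell\gg1$. We
prove a local estimate, uniform in $a$ and $\ell$, in which all norms are controlled by the
oscillation of $h$. We also show that such a layer solves \eqref{PME} up to an error
$O(1/\ell)$.

Section 3 closes a bootstrap around these two facts. Since $\ell$ grows like a power of $t$, the
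errors are summable in time, and the comparison principle controls $h$. H\"older regularity for
\eqref{PME} then makes the relative oscillation of $h$ small on each cell, whatever the total
amplitude. The appendices contain product estimates and the facts about \eqref{PME} that we use.

\section{Local Estimates for Thin Layers}

In this section we work in the units $(a,\ell)$.

\subsection{Preliminaries}

\subsubsection{Parameters and Weights}

Fix $a_*\ge1$ and a large number $K\ge2a_*$. We call $(a,\ell)$ \emph{admissible} if $\ell\ge K$
and $\ell^{-4}\le a\le a_*$, and we consider only admissible units. Then
\begin{equation}\label{par}
\e+\nu^{1/2}+\nu/\e\ls\mu\le K^{-1},\qquad \nu\ge\mu^{22}.
\end{equation}
Define
\[
\Lambda=\br{\mu\xi},\qquad \Gamma=\br{\e\xi},\qquad \omega=(K+|\xi|)\Gamma^{-3/2}.
\]
We have $a\Lambda\ls\Gamma\ls\Lambda\ls1+|\xi|/K$ and $\e(K+|\xi|)\ls\Gamma$. Hence
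\begin{equation}\label{sym}
\omega\Gamma\gs K,\qquad \omega^2\Lambda^2\gs K(K+|\xi|),\qquad
\omega\Lambda^{3/2}\gs|\xi|,\qquad \nu\omega^2\Lambda\ls a .
\end{equation}

\subsubsection{Functional Spaces}

Time ranges over $\R$. Let $\cH=L^2_{t,y}H^6$. For $f$ vanishing at $y=0$ put
\[
\nm f_{\cV_\pm}=\nm{\nabla_\e f}_{L^2_{t,y}H^{\pm6}}+\nu^{1/2}\nm{|\p_t|^{1/2}f}_{L^2_{t,y}H^{\pm6}} .
\]
The use of half a time derivative in a weak formulation is classical \cite{Ka}. For
$U=(\eta,\psi)$ and $F=(f,g)$, where $f$ is a functional on test functions, define
\begin{align*}
\nm U_\cX&=\nm{\omega\Lambda^2\eta}_{L^2H^6}+\nm{\omega^{-1}\p_t\eta}_{L^2H^6}+\nm{v[\psi]}_{\cV_+},\\
\nm F_\cY&=\sup\big\{|f[\varphi]|:\ \nm{v[\varphi]}_{\cV_-}\le1\big\}+\nm{\omega^{-1}g}_{L^2H^6}.
\end{align*}
Integrating $\frac d{dt}\nm{\Lambda\eta}_{H^6}^2$ shows that $\eta$ is continuous in time, with
\begin{equation}\label{sup}
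\nm{\Lambda\eta}_{L^\infty H^6}\ls\nm U_\cX .
\end{equation}
At each frequency we also have, for $w=v[\varphi]$,
\begin{equation}\label{trace}
\Gamma|\hat\varphi(1)|+\omega^{-1}|\xi\cdot\hat\varphi(1)|\ls[\hat w]_0,\qquad\text{where}\quad
[\hat w]_0^2:=\nm{\p_y\hat w}_{L^2_y}^2+\Gamma^2\nm{\hat w}_{L^2_y}^2 .
\end{equation}
Indeed, $\varphi(1)=\int_0^1w'\,dy$ bounds the first term, and the second when $\e|\xi|\le1$. When
$\e|\xi|\ge1$, use $\e|\xi\cdot\hat\varphi(1)|=|\hat w_{d+1}(1)|\ls\Gamma^{-1/2}[\hat w]_0$.

We need slightly more regularity in time. For a Banach space $E$ with a translation-invariant
norm, set
\[
\nm f_{E^\sharp}=\nm f_E+\sup_{s>0}s^{-\varsigma}\nm{\delta_sf}_E .
\]
We take $\varsigma=1/2$, which still allows a jump at $t=0$ in $(L^2_t)^\sharp$. The only
exception is the uniqueness proof, where $\varsigma=12/25$. All results of this section hold for
both values. By the Leibniz rule for $\delta_s$,
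\begin{equation}\label{principle}
\text{a bounded multilinear map that commutes with time translations is bounded on the $\sharp$ spaces.}
\end{equation}

\subsubsection{Local Norms}

Let $Q_j=B_j\times(-j,j)$ and $Q_j^T=Q_j\cap\{t<T\}$. With $T$ understood, $\nm W_j$ is the
infimum of the $\cX^\sharp$ norms of all extensions of $W|_{Q_j^T}$. In the same way $|F|_j$ is
defined from $\cY^\sharp$. A \emph{cutoff} is a function $\chi(x,t)$ with
$\nm{\p_t^i\chi}_{L^\infty H^{20}}\le C$ for $i\le2$.

\begin{lemma}\label{patch}
\begin{enumerate}
\item Multiplication by a cutoff is bounded on $\cX^\sharp$ and $\cY^\sharp$.
\item Let two systems of units have comparable $a$ and comparable $\ell$. Then the $\cX^\sharp$
norms of a difference $U-U'$ in the two systems are equivalent, and so are the $\cY^\sharp$ norms
of a residual. For $U$ itself on a cylinder of bounded size, the same holds up to an added term
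$CK|a/a'-1|$.
\item Suppose that $\overline{Q_j^T}$ is covered by the cylinders $Q_{1/2}$ of a bounded number of
translated, comparable systems of units. Then $\nm\cdot_j$ is bounded by $C$ times the sum of the
corresponding norms $\nm\cdot_1$, with the added terms from (2) in the case of $U$. The same holds
for $|\cdot|_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the weights $\br\xi$, $K+|\xi|$, $\Lambda$, $\Gamma$ satisfies
$m(\xi)\ls\br{\xi-\xi'}m(\xi')$. So cutoffs act boundedly on all the weighted spaces above. We
also have $\omega^{-1}\ls K^{-2}\omega\Lambda^2$ by \eqref{sym}, and
\begin{equation}\label{vchi}
v[\chi\psi]=\chi v[\psi]-\e(D\chi\cdot\psi)e_{d+1},\qquad \nm\psi_{\cV_\pm}\ls\nm{v[\psi]}_{\cV_\pm}.
\end{equation}
This proves (1) on $\cX$ and $\cY$, and \eqref{principle} applied to $(\chi,W)\mapsto\chi W$ gives
it on the $\sharp$ spaces. In (2) all the weights are comparable. Changing $a$ also adds a
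constant to $\eta$, and the constant $1$ has local norm $O(K)$. Part (3) follows from (1) and (2)
with a partition of unity.
\end{proof}

\subsection{Linear Navier--Stokes Estimates}

The linearization of $\cF$ at $U=0$ is
\[
\cL_0U=\Big(\varphi\mapsto\mathfrak b(v[\psi],w)+\iint D(1-\sigma\mu^2\Delta_x)\eta\cdot\varphi|_{y=1},\quad
\p_t\eta+D\cdot q\Big),
\]
where $\mathfrak b(v,w)=\iiint(-\nu\,v\cdot\p_tw+\frac12\dm_\e v:\dm_\e w)$. The form $\mathfrak b$ is
bounded on $\cV_+\times\cV_-$. We add a damping term and set $\cL U=\cL_0U+K^2(0,\eta)$.

\begin{theorem}\label{linear}
$\cL:\cX^\sharp\to\cY^\sharp$ is an isomorphism, and $\nm\cL+\nm{\cL^{-1}}\le C$. If $F=0$ for
$t<T$, then $\cL^{-1}F=0$ for $t<T$.
\end{theorem}

\begin{proof}
By \eqref{principle} it suffices to treat $\cX$ and $\cY$. Boundedness of $\cL$ follows from
\eqref{sym} and \eqref{trace}. Take the Fourier transform in $x$, replace $\p_t$ by $\zeta$ with
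$\operatorname{Re}\zeta\ge0$, and drop the hats. With $v=v[\psi]$ and
$S=1+\sigma\mu^2|\xi|^2\approx\Lambda^2$, we must solve
\begin{align}
\nu\zeta(v,w)_{L^2_y}+\tfrac12(\dm_\e v,\dm_\e w)_{L^2_y}+iS\eta\,\xi\cdot\overline{\varphi(1)}&=f[\varphi]
\quad\text{for all }\varphi,\label{ode1}\\
(\zeta+K^2)\eta+i\xi\cdot\psi(1)&=g .\label{ode2}
\end{align}
Korn's inequality in a slab \cite[Lemma 2.7]{B1}, localized in frequency, gives
$[v]_0\ls\nm{\dm_\e v}_{L^2_y}$. Eliminating $\eta$ adds to the form in \eqref{ode1} a term with
nonnegative real part. So the Lax--Milgram theorem gives a unique solution, which is holomorphic
in $\zeta$.

Let $[w]_\zeta^2=[w]_0^2+\nu|\zeta|\nm w_{L^2_y}^2$. Let $E$ be the sum of $\omega^{-1}|g|$ and the
norm of $f$ dual to $[\cdot]_\zeta$, and let $N=[v]_\zeta+\omega\Lambda^2|\eta|$. Take $\varphi=\psi$
in \eqref{ode1}, use \eqref{ode2}, and take real parts. This gives the first inequality below, and
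\eqref{ode2} with \eqref{trace} gives the second:
\begin{equation}\label{en}
[v]_0^2+K^2\Lambda^2|\eta|^2\ls EN,\qquad \omega^{-1}|\zeta||\eta|\ls E+[v]_0 .
\end{equation}
We claim that $N^2\ls E^2+EN$.

\emph{Case 1: $|\zeta|\ge\omega^2\Lambda^2$.} By \eqref{en}, $\omega\Lambda^2|\eta|\ls E+[v]_0$.
Taking absolute values in \eqref{ode1} with $\varphi=\psi$ gives
$\nu|\zeta|\nm v^2\ls EN+[v]_0^2+\omega\Lambda^2|\eta|[v]_0$. The claim follows.

\emph{Case 2: $|\zeta|\le\omega^2\Lambda^2$.} By \eqref{sym}, $\nu|\zeta|\ls a\Lambda\ls\Gamma$, so
$[\cdot]_\zeta\approx[\cdot]_0$. If $|\xi|\le K$, then $\omega\Lambda^2\ls K\Lambda$ and \eqref{en}
suffices. If $|\xi|>K$, take $\varphi=(1-\Gamma(1-y))_+^2\,\xi/|\xi|$, for which
$[w]_0\ls\Gamma^{3/2}$. Then \eqref{ode1} gives $\Lambda^2|\xi||\eta|\ls\Gamma^{3/2}(E+[v]_0)$, that
is, $\omega\Lambda^2|\eta|\ls E+[v]_0$. The claim follows again.

Thus $N+\omega^{-1}|\zeta||\eta|\ls E$. On the imaginary axis, Plancherel's theorem turns this into
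the bound for $\cL^{-1}$. For each $\xi$ the solution operator is holomorphic and polynomially
bounded in the right half-plane, so the last statement follows from the Paley--Wiener theorem.
\end{proof}

\begin{lemma}\label{comm}
For a cutoff $\chi$, we have $\nm{\cL(\chi W)-\chi\cL W}_{\cY^\sharp}\le CK^{-1}\nm W_{\cX^\sharp}$.
\end{lemma}

\begin{proof}
By \eqref{principle} we may drop $\sharp$. Let $W=(\eta,\psi)$. By \eqref{vchi},
\[
|\mathfrak b(v[\chi\psi],v[\varphi])-\mathfrak b(v[\psi],v[\chi\varphi])|\ls(\e+\nu)\nm W_\cX\nm w_{\cV_-}.
\]
The commutator $[D(1-\sigma\mu^2\Delta_x),\chi]\eta$ is a sum of derivatives of $\chi$ times $\eta$
or $\mu^2D^i\eta$, $i\le2$. By \eqref{trace}, its pairing with $\varphi(1)$ is at most
$C\nm{\Gamma^{-1}\Lambda^2\eta}_{L^2H^6}\nm w_{\cV_-}$, and $\Gamma^{-1}\ls K^{-1}\omega$. The second
component of the commutator is $\eta\,\p_t\chi+D\chi\cdot q$. For it we use
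$\omega^{-1}\ls K^{-2}\omega\Lambda^2$, $\omega^{-1}\ls K^{-1}\Gamma$ and \eqref{trace}.
\end{proof}

\begin{lemma}\label{lower}
Let $W=(\eta,\psi)\in\cX^\sharp$. On $\{t<T\}$, the pair $K^2(0,\eta)$ agrees with an element of
$\cY^\sharp$ of norm at most $K^{-1}\nm W_{\cX^\sharp}+C_K\nm\eta_{L^2(\{t<T\})}$.
\end{lemma}

\begin{proof}
Let $\eta_1$ be the even reflection of $\eta|_{t<T}$ across $t=T$, and put
$m=\nm{\omega^{-1}\eta_1}_{L^2H^6}$. Since $\nm{\omega^{-1}\p_t\eta_1}_{L^2H^6}\ls\nm W_\cX$, we have
$\nm{(0,\eta_1)}_{\cY^\sharp}\ls m+m^{1-\varsigma}\nm W_\cX^\varsigma$. Splitting frequencies at
$|\xi|=N\ge1$ and using \eqref{sym} gives $m\ls N^{-1}\nm W_\cX+N^7\nm{\eta_1}_{L^2}$. Choose $N$
large depending on $K$, and apply Young's inequality.
\end{proof}

\subsection{Nonlinear Estimates}

Coefficients are measured in the Banach algebra $\cB$ of Lemma \ref{prod}, with norm
\[
\nm c_\cB=\nm c_{L^\infty_{t,y}H^6}+\mu^{-1}\nm{\nabla_\e c}_\cH+\nu^{1/2}\nm{\p_tc}_\cH .
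\]

\begin{theorem}\label{nonlinear}
There is $\delta_0>0$, independent of $K$ and of the units, such that $\cF$ is a $C^1$ map from
$\{\nm U_{\cX^\sharp}<\delta_0\}$ to $\cY^\sharp$, with $\cF(0)=0$ and
\[
\nm{\cF'(U)-\cL_0}_{\cX^\sharp\to\cY^\sharp}\le C\nm U_{\cX^\sharp}.
\]
Each term of \eqref{F} is separately bounded in $\cY^\sharp$ by $C\nm U_{\cX^\sharp}$.
\end{theorem}

\begin{proof}
We show that each term is a power series in $U$ whose radius and bounds are uniform. This implies
all the statements.

\emph{Step 1: Coefficients.} The functions $J-1$ and $\e DZ$ are obtained from $\eta$ by Fourier
multipliers $m(y,\xi)$. Since
$|\p_y^j\hat\rho(\mu(1-y)\xi)|\ls(\mu|\xi|)^j\br{\mu(1-y)\xi}^{-2}$, these satisfy
\[
|m|\ls\Lambda,\qquad \nm m_{L^2_y}\ls\Lambda^{1/2},\qquad
\nm{\p_ym}_{L^2_y}+\e|\xi|\nm m_{L^2_y}\ls\mu|\xi|\Lambda^{1/2}.
\]
By \eqref{sym}, \eqref{sup} and \eqref{principle}, the linear maps $U\mapsto J-1$ and
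$U\mapsto\e DZ$ are bounded from $\cX^\sharp$ to $\cB^\sharp$. Likewise $U\mapsto\nu^{1/2}\p_tZ$ is
bounded into $\cH^\sharp$. Hence $J^{-1}$, $M$ and the coefficients of $\nabla_\cA$ are power series
with values in $\R\oplus\cB^\sharp$. By Lemma \ref{prod}(1) and (2), $u=Mv$ and
$\nabla_\e u=M\nabla_\e v+(\nabla_\e M)v$ are power series with values in $\cH^\sharp$. Here the
factor $\mu^{-1}$ in Lemma \ref{prod}(2) is canceled by $\nm{\nabla_\e M}_{\cH^\sharp}\ls\mu$.

\emph{Step 2: Bulk terms.} The first term of $\cF_1$ is a sum of terms
$-\nu\iiint c_1v\,\p_t(c_2w)$ with $c_1,c_2\in\R\oplus\cB^\sharp$. These are bounded by Plancherel's
theorem in $t$, Lemma \ref{prod}(1) and \eqref{principle}. Every other bulk term has one of the
forms
\[
\iiint f\,\nabla_\e w,\qquad \mu\iiint fg\,w,
\]
where $f$ and $g$ are power series with values in $\cH^\sharp$. The factor $\mu$ comes from
$\nabla_\e M$, from $\nu/\e$, or from $\nu\,\p_tZ$, by \eqref{par}. The first form is bounded
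directly, and the second by Lemma \ref{prod}(3).

\emph{Step 3: Curvature.} Let
$\nm f_\cC=\nm f_{L^\infty H^6}+\mu^2\e^{-1}\nm{\omega f}_{L^2H^7}$. The weight $m=\omega\br\xi^7$ is
increasing in $|\xi|$ and doubling, so $m(\xi)\ls m(\xi')+m(\xi-\xi')$. Since
$\nm{\hat f}_{L^1}\ls\nm f_{H^6}$, it follows that $\cC$ is a Banach algebra. We have
$\nm{\e D\eta}_\cC\ls\nm U_\cX$. Therefore $P=\e D\eta\,(1+|\e D\eta|^2)^{-1/2}$ is a power series
with values in $\cC^\sharp$. By \eqref{trace}, the capillary term satisfies
\[
\Big|\sigma\mu^2\e^{-1}\iint(D\cdot P)\,D\cdot\varphi(1)\Big|\ls\nm P_\cC\nm w_{\cV_-}.
\]
The remaining terms are linear.
\end{proof}

From now on $K\ge10/\delta_0$. The next result is the main local estimate.

\begin{proposition}\label{LE}
Let $\nm U_3\le K^{-1}$ and $\nm{U'}_3\le K^{-1}$, and let $W=U-U'$ have surface component $\eta$.
Then
\[
\nm W_1\le C|\cF(U)-\cF(U')|_2+CK^{-1}\nm W_3+C_K\nm\eta_{L^2(Q_2^T)} .
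\]
\end{proposition}

\begin{proof}
Extend $U'$ and $W$ from $Q_3^T$ with at most twice their norms. By Theorem \ref{nonlinear} and
the locality of $\cF$,
\[
|\cL_0W|_2\le|\cF(U)-\cF(U')|_2+CK^{-1}\nm W_3 .
\]
Take $\chi\in C_c^\infty(Q_2)$ with $\chi=1$ on $Q_1$. Then
$\cL(\chi W)=\chi\cL_0W+[\cL,\chi]W+K^2(0,\chi\eta)$. By Lemmas \ref{patch}, \ref{comm} and
\ref{lower}, the right side agrees on $\{t<T\}$ with some $F\in\cY^\sharp$ that obeys the stated
bound. By Theorem \ref{linear}, $\chi W=\cL^{-1}F$ on $\{t<T\}$.
\end{proof}

\subsection{Lubrication Estimate}

Let $\phi_0(y)=\frac12y^2-\frac16y^3$.

\begin{lemma}\label{flux}
Let $\nm U_{\cX^\sharp}<\delta_0$ and $h=1+\eta$. There are $e_1$ and $e_2$, depending on $U$
locally in time, such that $\nm{e_1}_{L^2H^3}+\nm{e_2}_{L^2H^3}\le C$ and
\[
\cF_1(U)[\phi_0h^3b]=\iint\big(q+\tfrac13h^3Dh+\mu e_1\big)\cdot b+\nu\iint e_2\cdot\p_tb
\qquad\text{for all }b\in C_c^\infty(\R^{d+1};\R^d).
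\]
\end{lemma}

\begin{proof}
By density, $\varphi=\phi_0h^3b$ may be used as a test function. We must show that all terms other
than those displayed with $q$, $Dh$ and $e_2$ are $O(\mu\nm b_{L^2H^{-3}})$.

By \eqref{sup} and the symbol bound for $\hat\rho$, the functions $J-h$, $\e DZ$ and $\nabla_\e M$
are $O(\mu)$ in $L^\infty_{t,y}H^5$. Also $\e Dv$ and $\p_yv_{d+1}=-\e D\cdot v'$ are $O(\mu)$ in
$L^2_{t,y}H^5$. So, up to $O(\mu)$ in $L^2_{t,y}H^5$, the only nonzero entries of $\nabla_\cA u$ are
the vertical derivatives of $u'$, which equal $h^{-2}\p_y^2\psi$. In the same way, up to
$O(\mu\nm b_{L^2H^{-3}})$ in $L^2_{t,y}H^{-5}$, the only nonzero entries of $\nabla_\cA(Mw)$ are
$h\phi_0''b$. Up to an allowed error, the viscous term is therefore
\[
\iiint(1-y)\,\p_y^2\psi\cdot b=\iint q\cdot b .
\]
The gravity term is exactly $\frac13\iint h^3Dh\cdot b$. The capillary term is
$O(\mu^2\nm b_{L^2H^{-3}})$, since $\eta\in L^2H^6\cap L^\infty H^6$.

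In the first term of \eqref{F}, the part where $\p_t$ falls on $b$ defines $e_2$. All remaining
inertial terms are at most $C\mu$ times a product of two factors chosen from $u$, $\nabla_\e u$,
$\nu^{1/2}\p_t(JM)$, $\nu^{1/2}\p_tZ$ and $\nu^{1/2}\p_t\eta$. This product multiplies bounded
coefficients and at most one derivative of $b$. Each factor is bounded in $\cH^\sharp$, and hence
in $L^4_tL^2_yH^6$ by Lemma \ref{besov}. So these terms are allowed errors too.
\end{proof}

\section{Global Wellposedness for Large Amplitude}

\subsection{Preliminaries}

We now return to the original variables and prove both theorems together. Let $\alpha\in(0,1]$ be
the H\"older exponent in Lemma \ref{holder}, and define
\[
\begin{array}{lllll}
\text{for Theorem \ref{T1}:}&n=0,&\kappa=0,&\gamma=0,&t_*=L^2+t_+,\\[2pt]
\text{for Theorem \ref{T2}:}&n=d,&\kappa=\alpha/40,&\gamma=1/16,&t_*=L^2+t_++L^2|x/L|^{3d+2}.
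\end{array}
\]
In both cases put
\[
\beta=\frac1{3n+2},\qquad R(x,t)=(t_*/L^2)^\beta,\qquad R_0=R(\cdot,0).
\]
Then $R\ge1$ and $|D^jR|\ls L^{-j}R^{1-j}$ for $j=1,2$. Also $\alpha(\gamma-\frac32\kappa)\ge\kappa$.
After enlarging $A$, the hypotheses give
\begin{equation}\label{data}
A^{-1}R_0^{-n-\kappa}\le h_0\le AR_0^{-n},\qquad |D^ih_0|\le Ah_0(LR_0)^{-i},\qquad
|D^i\p_z^ju_0'|\le Ah_0^{3-j}(LR_0)^{-1-i}.
\end{equation}
By Lemma \ref{barrier} there is $A_0\ge A$, depending only on $A$, such that
\begin{equation}\label{hbar}
A_0^{-1}R^{-n-\kappa}\le\bar h\le A_0R^{-n}\qquad(t\ge0).
\end{equation}
We set $a_*=4A_0$. The remaining constants are chosen in this order: $K$ large, then $r$ small,
then $L$ large. None of them depends on $T$.

\subsubsection{Cells}

The \emph{cell} of a point $(x_0,t_0)$ is the system of units with origin at that point and
\[
a=h(x_0,t_0),\qquad \ell=rLR(x_0,t_0)^{1-\gamma}.
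\]
In a cell, $Q_j$ is the set $\{|x-x_0|<j\ell,\ |t-t_0|<j\tau\}$.

\begin{definition}
A solution on $\{t<T\}$, $T\ge0$, is \emph{controlled} if at every point with $t_0\le T$
\begin{equation}\label{control}
(4A_0)^{-1}R^{-n-\kappa}\le h\le4A_0R^{-n},\qquad\text{and}\qquad
\nm U_1\le K^{-3}\ \text{ in the cell of that point.}
\end{equation}
\end{definition}

The first condition makes the cell admissible when $L$ is large. Since $t_*=L^2R^{3n+2}$, it also
gives
\begin{equation}\label{tau}
r^2L^2\le r^2t_*R^{-2\gamma}\ls\tau\ls r^2t_*R^{3\kappa-2\gamma}\le r^2t_* .
\end{equation}
Consequently $R=(1+O(r))R(x_0,t_0)$ on $Q_{100}$.

\begin{definition}\label{finite}
A solution has \emph{finite norm} if, for every $T>0$, the $\cX^\sharp$ norm of its restriction to
$\{|x-x_0|<\ell,\ -\tau<t<T\}$, taken in the cell of $(x_0,0)$, is bounded uniformly in $x_0$.
\end{definition}

Finiteness does not depend on the choice of $K$ or $r$, and no smallness is required.

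\subsubsection{Initial Data}

\begin{lemma}\label{init}
Consider a cell for which the first condition in \eqref{control} holds, $Q_{20}$ meets $\{t<0\}$,
and $\delta:=|h_0(x_0)/a-1|\ls K^{-3}$. Then, with $T=\infty$,
\[
\nm{U_0}_{30}+|F_0|_{20}\le CK(\delta+r).
\]
\end{lemma}

\begin{proof}
On $B_{100}$ we have $R_0\approx R(x_0,t_0)$, so $\ell\ls rLR_0$. By \eqref{data}, in the units of
the cell, $\eta_0=O(\delta+r)$ in $C^9$ and $\psi_0=O(r)$ in $C^8$. Since
$\omega\Lambda^2\ls K\br\xi^3$, the bound for $U_0$ follows.

By Theorem \ref{nonlinear}, $|\cF(U_0)|_{25}\le CK(\delta+r)$. This residual does not depend on
time. Testing it with a fixed function of $t$ times $\varphi(x,y)$ shows that, after a cutoff in
$x$, it obeys the same bound in the purely spatial version of the $\cY$ norm. A smooth compactly
supported function of $t$ times $\one_{t<0}$ belongs to $(L^2_t)^\sharp$. This gives the bound for
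$F_0$.
\end{proof}

In particular, $U_0$ is a controlled solution on $\{t<0\}$.

\subsection{Comparison Estimates}

Let $U$ be a controlled solution on $\{t<T\}$. The errors in Lemma \ref{flux} are not bounded
pointwise in time, so we average. Fix $0\le\rho_0\in C_c^\infty(0,1)$ with $\int\rho_0=1$, and put
\[
\epsilon=(LR)^{-1},\qquad \theta=\epsilon t_*,\qquad
\tilde h(x,t)=\int_0^1\rho_0(s)\,h(x,t-s\theta(x,t))\,ds .
\]
Then $\tilde h=h_0$ for $t\le0$. Also $0\le\p_t\theta\le\epsilon$ and
$|D^j\theta|\ls\theta(LR)^{-j}$ for $j\le2$.

\begin{lemma}\label{approx}
For $t\le T$, the function $\tilde h$ is $C^2$ in $x$ and $C^1$ in $t$, and
\[
|\tilde h-h|\le\epsilon^{1/4}h,\qquad
\Big|\p_t\tilde h-\tfrac1{12}\Delta_x\tilde h^4\Big|\le C\big(\epsilon^{1/4}+\one_{t<\theta}\big)\frac{\tilde h}{t_*}.
\]
\end{lemma}

\begin{proof}
Fix a point and use the units of its cell. We test \eqref{sol} with $\phi_0h^3b$ and apply Lemma
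\ref{flux} to $U$. If $Q_1$ meets $\{t<0\}$, we also apply it to $U_0$, which is allowed by
\eqref{sup} and Lemma \ref{init}. On $Q_{1/2}^T$ we obtain
\[
q+\tfrac13h^3Dh+\mu e_1-\nu\p_te_2=\one_{t<0}\big(q_0+\tfrac13h_0^3Dh_0+\mu e_1[U_0]\big),\qquad
\p_th+D\cdot q=\one_{t<0}D\cdot q_0 .
\]
Subtracting the divergence of the first equation from the second gives
\begin{equation}\label{pert}
\p_th-\tfrac1{12}\Delta_xh^4=-\tfrac1{12}\one_{t<0}\Delta_xh_0^4+\mu e_3+\nu\p_te_4,\qquad
\nm{e_3}_{L^2L^\infty}+\nm{e_4}_{L^2L^\infty}\le C .
\end{equation}

In these units the averaging time is $\vartheta=\theta/\tau$. At the center of the cell,
\eqref{tau} gives
\[
C_r^{-1}\epsilon\le\vartheta\le C_r\epsilon R^{2\gamma}\ll1,\qquad \mu=r^{-1}\epsilon R^\gamma .
\]
Since $\p_t\eta$ is bounded by $C_K$ in $L^2H^5$, $h$ is bounded in $C^{1/2}_tC^2_x$. Write
\[
\tilde h-h=\int\vartheta^{-1}\rho_0(s/\vartheta)\,\big(h(x,t-s)-h(x,t)\big)\,ds
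\]
and use $|D^j\vartheta|\ls\vartheta$. This shows $\nm{\tilde h-h}_{C^2_x}\le C_K\vartheta^{1/2}$. Hence
$\Delta_x\tilde h^4$ differs from the average of $\Delta_xh^4$ by at most $C_K\vartheta^{1/2}$. Next,
$\p_t\tilde h$ differs from the average of $\p_th$ by at most $C_K\epsilon\vartheta^{-1/2}$. Finally,
the average of $\mu e_3+\nu\p_te_4$ is $O(\mu\vartheta^{-1/2}+\nu\vartheta^{-3/2})$.

We return to the original variables. The sum of these errors is at most
\[
C_K\frac a\tau\Big(\vartheta^{1/2}+(\epsilon+\mu)\vartheta^{-1/2}+\mu^2\vartheta^{-3/2}\Big)
\le C_r\frac a{t_*}\epsilon^{1/2}R^{4\gamma}\le C_rL^{-1/4}\epsilon^{1/4}\frac a{t_*}.
\]
For large $L$ we have $C_rL^{-1/4}\le1$, and likewise $C_K\vartheta^{1/2}\le\epsilon^{1/4}$.

The first term on the right of \eqref{pert} contributes only if $t<\theta$. In that case
$t_*(x,0)\ge t_*/2$, and $h_0\le2h$ by \eqref{sup}. So \eqref{data} gives
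$|\Delta_xh_0^4|\ls h_0^4(LR_0)^{-2}\ls h/t_*$.
\end{proof}

For $t>0$ we have $\epsilon^{1/4}+\one_{t<\theta}\le2\epsilon^{1/4}(t_*/t)^{1/4}$. Therefore
\begin{equation}\label{k}
\Big|\p_t\tilde h-\tfrac1{12}\Delta_x\tilde h^4\Big|\le k(t)\tilde h,\qquad
k(t)=\frac{CL^{-1/4}}{(1+t/L^2)^{\beta/4}\,t^{1/4}(L^2+t)^{3/4}},\qquad
\int_0^\infty k\le CL^{-1/4}.
\end{equation}

\begin{proposition}\label{compare}
A controlled solution satisfies \eqref{sandwich} for $0\le t\le T$. For $t\le T$ it satisfies
\begin{equation}\label{better}
(2A_0)^{-1}R^{-n-\kappa}\le h\le2A_0R^{-n}.
\end{equation}
In the cell of any point with $t_0\le T$, we have $|h/a-1|\le Cr^\alpha$ on $Q_{100}^T$.
\end{proposition}

\begin{proof}
Let $\lambda_\pm(t)=\exp(\pm\int_0^tk)$ and $s_\pm(t)=\int_0^t\lambda_\pm^3$. By \eqref{k},
$\tilde h/\lambda_+$ is a subsolution of \eqref{PME} in the time variable $s_+$. Likewise
$\tilde h/\lambda_-$ is a supersolution in the variable $s_-$. Lemma \ref{cp} gives
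\begin{equation}\label{squeeze}
\lambda_-(t)\,\bar h(x,s_-(t))\le\tilde h(x,t)\le\lambda_+(t)\,\bar h(x,s_+(t)).
\end{equation}
With Lemma \ref{approx} this proves \eqref{sandwich}, and then \eqref{hbar} gives \eqref{better}.

Now fix a cell, and evaluate $R$ and $t_*$ at its center. Let $t_1=\min(T,t_0+100\tau)$,
$m=C_1R^{-n}$ and $\lambda=c_1LR$. Consider
\[
G(x,t)=m^{-1}\tilde h(x_0+\lambda x,\ t_1+\lambda^2m^{-3}t)\qquad\text{on }B_1\times(-1,0].
\]
Here $\lambda^2m^{-3}=c_1^2C_1^{-3}t_*$. For small $c_1$, the functions $R$ and $t_*$ vary only by a
bounded factor on the corresponding cylinder. So we can fix $C_1$ and $c_1$, depending only on
$A$, such that $0<G\le1$ and, by Lemma \ref{approx}, $|\p_tG-\frac1{12}\Delta_xG^4|\le1$. Lemma
\ref{holder} and \eqref{tau} then give
\[
\operatorname*{osc}_{Q_{100}^T}\tilde h\ls R^{-n}\Big(\frac\ell{LR}+\sqrt{\frac\tau{t_*}}\,\Big)^\alpha
\ls r^\alpha R^{-n-\alpha(\gamma-\frac32\kappa)}\le r^\alpha R^{-n-\kappa}\ls r^\alpha a .
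\]
We may replace $\tilde h$ by $h$ once $L^{-1/4}\le r^\alpha$.
\end{proof}

\subsection{A Priori Estimates}

\begin{theorem}\label{apriori}
A controlled solution on $\{t<T\}$ satisfies $\nm U_{20}\le C_Kr^\alpha$ in the cell of every point
with $t_0\le T$.
\end{theorem}

\begin{proof}
Let $N\le K^{-3}$ be the supremum of $\nm U_1$ over these cells. By Proposition \ref{compare}, the
cells centered in $\overline{Q_{20}^T}$ have the same $a$ and $\ell$ as the given cell, up to factors
$1+O(r^\alpha)$. So Lemma \ref{patch} gives
\begin{equation}\label{cover}
\nm U_{20}\le C(N+Kr^\alpha)\le K^{-1}.
\end{equation}
We apply Proposition \ref{LE} with $U'=0$. By Lemma \ref{init}, $|F_0|_2\le CKr^\alpha$. By
Proposition \ref{compare}, $\nm\eta_{L^2(Q_2^T)}\le Cr^\alpha$. Hence
$N\le CK^{-1}N+C_Kr^\alpha$. For large $K$ this gives $N\le C_Kr^\alpha$, and \eqref{cover}
completes the proof.
\end{proof}

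\subsection{Global Wellposedness}

The depth need not be bounded below, so we construct the solution directly.

\begin{theorem}\label{extend}
A controlled solution on $\{t<T\}$ extends to a controlled solution on $\{t<T+1\}$.
\end{theorem}

\begin{proof}
\emph{Step 1: Covering.} Consider the cells centered at time $T$. Choose a maximal family of them,
with balls $B^j=B(x_j,\ell_j)$, such that the balls $\frac1{10}B^j$ are disjoint. Since
$\ell(\cdot,T)$ has Lipschitz constant $O(r)$, the balls $\frac12B^j$ cover $\R^d$. Each $20B^j$
meets a bounded number of the others. By Proposition \ref{compare}, such neighbors have the same
units up to factors $1+O(r^\alpha)$.

Take a partition of unity $\chi_j\in C_c^\infty(B^j)$, and functions
$\tilde\chi_j\in C_c^\infty(2B^j)$ equal to $1$ on $B^j$, all of them cutoffs in cell $j$. We write
$\nm\cdot_{j;i}$ and $|\cdot|_{j;i}$ for the local norms on $Q_i^{T+1}$ in cell $j$.

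Let $\mathbf X$ and $\mathbf Y$ be the Banach spaces of differences and of residuals on
$\{t<T+1\}$ that vanish for $t<T$. Their norms are $\sup_j\nm\cdot_{j;1}$ and
$\sup_j|\cdot|_{j;1}$. By \eqref{tau}, $\tau_j\gg1$. So by Lemma \ref{patch}, replacing $Q_1$ by
$Q_{10}$ gives equivalent norms.

\emph{Step 2: A first extension.} By Theorem \ref{apriori}, the restriction of $U$ to $Q_{20}^T$ in
cell $j$ has an extension $U_j$ of norm at most $C_Kr^\alpha$. Let $U^0=U$ for $t<T$ and
$U^0=\sum_j\chi_jU_j$ for $t\ge T$, the sum being taken in the original variables. The second
formula holds on all of $Q_{10}$ in each cell of the family. By Lemmas \ref{patch} and \ref{init}
and Theorem \ref{nonlinear},
\[
\sup_j\nm{U^0}_{j;10}+\nm{\cF(U^0)-F_0}_{\mathbf Y}\le C_Kr^\alpha .
\]

\emph{Step 3: An approximate inverse.} Let $\cL_j$ be the operator $\cL$ of cell $j$. For
$F\in\mathbf Y$ put
\[
W_j=(\eta_j,\psi_j)=\cL_j^{-1}(\chi_jF),\qquad \cP F=\sum_j\tilde\chi_jW_j .
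\]
By Theorem \ref{linear}, $W_j$ is well defined on $\{t<T+1\}$, vanishes for $t<T$, and has norm
$O(\nm F_{\mathbf Y})$. So $\nm{\cP F}_{\mathbf X}\le C\nm F_{\mathbf Y}$.

Suppose $\sup_j\nm{U'}_{j;10}\le K^{-1}$. In cell $j$,
\[
\cF'(U')(\tilde\chi_jW_j)-\chi_jF
=(\cF'(U')-\cL_0)(\tilde\chi_jW_j)+[\cL_j,\tilde\chi_j]W_j-K^2(0,\tilde\chi_j\eta_j).
\]
The left side is supported in $3B^j\times[T,T+1)$. In the units of the cell this time interval has
length $1/\tau_j$, so \eqref{sup} gives $\nm{\eta_j}_{L^2}\ls\tau_j^{-1/2}\nm F_{\mathbf Y}$. We
estimate the three terms on the right by Theorem \ref{nonlinear}, Lemma \ref{comm} and Lemma
\ref{lower}, respectively. Summing over neighbors gives
\[
\nm{\cF'(U')\cP F-F}_{\mathbf Y}\le\big(CK^{-1}+C_K(rL)^{-1}\big)\nm F_{\mathbf Y}\le\tfrac12\nm F_{\mathbf Y}.
\]

\emph{Step 4: Contraction.} By Steps 2 and 3, the map $F\mapsto F-\cF(U^0+\cP F)+F_0$ is a
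contraction of a ball of radius $C_Kr^\alpha$ in $\mathbf Y$ into itself. Its fixed point gives a
solution $U=U^0+\cP F$ on $\{t<T+1\}$ with $\sup_j\nm U_{j;10}\le C_Kr^\alpha$.

It remains to check \eqref{control}. By \eqref{sup}, $h$ changes by a factor $1+O(C_Kr^\alpha)$
during $[T,T+1]$. So the first condition follows from \eqref{better}. For the second, take a point
with $t_0\le T+1$. If its cylinder $Q_1$ lies in $\{t<T\}$, the bound is already known. Otherwise
choose $j$ with $x_0\in\frac12B^j$. The cell of the point has the same units as cell $j$ up to
factors $1+O(C_Kr^\alpha)$, and its $Q_1$ lies in the $Q_{10}$ of cell $j$. So
$\nm U_1\le C_Kr^\alpha\le K^{-3}$ by Lemma \ref{patch}.
\end{proof}

Induction on $T=0,1,2,\dots$ gives a global solution $U$ with $\nm U_{20}\le C_Kr^\alpha$ in every
cell. For $0\le t_0\le T$, the units at $(x_0,t_0)$ and at $(x_0,0)$ differ by at most a factor
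$C_T$. So $U$ has finite norm. By \eqref{sup} and Lemma \ref{embed}, $h$ and $u$ are continuous, and
they therefore attain the data.

\begin{proposition}
$U$ is the only solution of finite norm.
\end{proposition}

\begin{proof}
Let $U'$ be another such solution, and suppose that $W=U'-U$ vanishes for $t<T$. Use the cells of
Step 1 above. By Lemma \ref{patch}, $W$ has extensions $W_j$ from $Q_4^{T+1}$ that are bounded in
$\cX^\sharp$, with $\varsigma=1/2$, uniformly in $j$. For $0<s<1$ and $s'=s/\tau_j$, we have
$W=W_j-W_j(\cdot-s')$ on $Q_3^{T+s}$. Moreover
\[
\nm{\delta_{s''}\delta_{s'}W_j}_\cX\le2\min(s',s'')^{1/2}\nm{W_j}_{\cX^\sharp}.
\]
We now switch to $\varsigma=12/25$ and take the local norms on $\{t<T+s\}$. The last bound shows
that $\sup_j\nm W_{j;3}\to0$ as $s\to0$. So Proposition \ref{LE} applies to $U$ and $U'$ for small
$s$. With Lemma \ref{patch} and \eqref{sup}, it gives
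\[
\sup_j\nm W_{j;1}\le\big(CK^{-1}+C_Ks^{1/2}\big)\sup_j\nm W_{j;1}.
\]
Thus $W=0$ for $t<T+s$ when $s$ is small. Hence the supremum of such $T$ is infinite.
\end{proof}

\begin{proposition}
There is a pressure $p$ such that $\p_tu$, $\nabla^2u$ and $\nabla p$ are locally in $L^2$, up to the
boundary, for $t>0$, and \eqref{NS} holds almost everywhere.
\end{proposition}

\begin{proof}
We use the time dilation device of \cite{An}. Fix $T$ and let $U^\lambda(t)=U(\lambda t)$, with
$\lambda>1$ close to $1$. Let $\cF_t$ be the sum of the terms in \eqref{F} that contain a time
derivative. Then
\[
\cF(U^\lambda)=F_0+(1-\lambda^{-1})\cF_t(U^\lambda).
\]
Consider the cells with $t_0\le T$. Since $U^\lambda=U$ for $t<0$, only those with
$|t_0|\le T+3\tau$ matter. In their units the dilation differs from the identity by at most
$C_T(\lambda-1)$ on $Q_3$. So $\nm{U^\lambda}_3\le K^{-1}$, and
$|\cF(U^\lambda)-\cF(U)|_2\le C(\lambda-1)$ by Theorem \ref{nonlinear}. Since $\p_t\eta$ is bounded in
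$L^2$, we also have $\nm{\eta^\lambda-\eta}_{L^2(Q_2^T)}\le C_{K,T}(\lambda-1)$.

Apply Proposition \ref{LE}, take the supremum over the cells, and absorb as in Theorem
\ref{apriori}. This gives $\nm{U^\lambda-U}_1\le C_{K,T}(\lambda-1)$. Hence $t\,\p_tU$ is locally in
$\cX$, and $\p_tu+u\cdot\nabla u$ is locally in $L^2$ for $t>0$.

For almost every $t$, then, $u(t)$ is a weak solution of the stationary Stokes system with a force
in $L^2_{\mathrm{loc}}$. The surface is $C^4$ and the prescribed stress on it is $C^2$. The pressure
and the local $H^2\times H^1$ bounds follow from the standard theory of that system; see
\cite{B1,GT1}.
\end{proof}

\subsection{Large-Time Behavior}

The parameters $K$ and $r$ are now fixed in terms of $A$ and $\sigma$, and constants may depend on
them.

\begin{proof}[Proof of Theorem \ref{T1}]
Here $a\approx1$ and $\ell^2\approx\tau\approx L^2+t$. The bound for $D^ih$ follows from
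\eqref{sup}, and the bound for $u$ from Lemma \ref{embed}. Since $A^{-1}\le\bar h\le A$, equation
\eqref{PME} is uniformly parabolic, and interior regularity \cite{LSU} gives
$|t\,\p_t\bar h|\le C$. With \eqref{sandwich}, this proves the first bound in \eqref{decay}.

Let $h_\lambda(x,t)=h(\lambda x,\lambda^2t)$, and define $\tilde h_\lambda$ in the same way. By
\eqref{k}, $\tilde h_\lambda$ solves \eqref{PME} with an error $O(\lambda^2k(\lambda^2t))$. As
$\lambda\to\infty$, this error and $h_\lambda-\tilde h_\lambda$ tend to zero locally uniformly for
$t>0$. By Lemma \ref{holder}, every sequence $\lambda\to\infty$ has a subsequence along which
$h_\lambda$ converges locally uniformly, for $t>0$, to a bounded positive weak solution of
\eqref{PME}.

In each cell, \eqref{trace} gives $\int_{t_0}^{t_0+\tau}|q(x_0,t)|\,dt\ls\tau/\ell$. Summing over
cells gives $\int_0^t|q|\,dt\ls(L^2+t)^{1/2}$. Since $\p_th+D\cdot q=0$, it follows that
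\[
\Big|\int\big(h_\lambda(t)-h_\lambda(0)\big)\phi\Big|\ls(t+L^2\lambda^{-2})^{1/2}\nm{D\phi}_{L^1}
\qquad\text{for }\phi\in C_c^\infty(\R^d).
\]
So every limit has initial trace $\Theta$. By Lemma \ref{known}(3), every limit equals
$\bar h_\Theta$. Taking $t=1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We have already proved \eqref{sandwich}. By Lemma \ref{embed}, $u$ is bounded, so
$|q|\ls h\ls(1+|x|/L)^{-d}$. Test $\p_th+D\cdot q=0$ with $\phi(x/\lambda)$, where
$\phi\in C_c^\infty$ is radially decreasing and equals $1$ near $0$. The flux term is
$O(L^d/\lambda)$. Letting $\lambda\to\infty$ gives $\int h(t)=V$.

Let $\delta>0$. Choose $t_1$ so large that $\int_{t_1}^\infty k\le\delta$ and
$\epsilon^{1/4}\le\delta$ for $t\ge t_1$. Let $G$ solve \eqref{PME} with $G(0)=\tilde h(t_1)$. Its
mass $V_1$ satisfies $|V_1-V|\le\delta V$. Repeating the proof of \eqref{squeeze} from time $t_1$
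gives
\[
e^{-\delta}G(x,s_-(t))\le\tilde h(x,t)\le e^\delta G(x,s_+(t)),\qquad
e^{-3\delta}\le\frac{s_\pm(t)}{t-t_1}\le e^{3\delta}.
\]
By Lemma \ref{known}(2), we may replace $G$ by $\cS_{V_1}$, with an error that tends to zero in the
norms of \eqref{huppert}. We have $\cS_V(x,st)=t^{-d\beta}\cS_V(xt^{-\beta},s)$, and
$(V,s)\mapsto\cS_V(\cdot,s)$ is continuous with values in $L^1\cap L^\infty$. So the upper limit of
the expression in \eqref{huppert} is bounded by a quantity that tends to zero with $\delta$.
\end{proof}

\appendix

\section{Analytic Tools}

\subsection{Continuity and Temporal Derivative}

\begin{lemma}\label{besov}
Let $E$ be a Banach space, $1\le m\le m'\le\infty$, and $1/m-1/m'<\varsigma$. Then
$(L^m_tE)^\sharp\subset L^{m'}_tE$. If $m'=\infty$, the functions are continuous.
\end{lemma}

\begin{proof}
The Littlewood--Paley piece of $f$ at time frequency $2^j$, $j\ge0$, has $L^m_tE$ norm
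$O(2^{-j\varsigma})$. Apply Bernstein's inequality and sum.
\end{proof}

\begin{lemma}\label{embed}
Let $0<\iota\le1/22$ and $1/m=1/2-\iota<\varsigma$. Then
\[
\nm f_{L^m_tL^\infty_yH^{\pm6}}\ls\nu^{-\iota}\nm f_{\cV_\pm},\qquad
\nm f_{L^\infty_{t,y}H^6}\le C_\iota\nu^{-\iota}\nm f_{\cV_+^\sharp},
\]
and the elements of $\cV_+^\sharp$ are continuous. For $\iota=1/22$ we have $m=11/5$ and
$\nu^{-\iota}\le\mu^{-1}$.
\end{lemma}

\begin{proof}
Decompose $f=\sum_{j\ge0}f_j$, where $f_j$ has time frequency about $2^j/\nu$, and at most $2/\nu$ if
$j=0$. Since $f_j$ vanishes at $y=0$,
\[
\nm{f_j}_{L^2_tL^\infty_yH^{\pm6}}^2\le2\nm{f_j}_{L^2_{t,y}H^{\pm6}}\nm{\p_yf_j}_{L^2_{t,y}H^{\pm6}}
\ls2^{-j/2}\nm f_{\cV_\pm}^2 .
\]
Bernstein's inequality costs a factor $(2^j/\nu)^\iota$, and the sum converges. The second estimate
and the continuity follow from the first, \eqref{principle} and Lemma \ref{besov}. The last
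statement follows from \eqref{par}.
\end{proof}

\subsection{Products in Sobolev Space}

\begin{lemma}\label{prod}
\begin{enumerate}
\item $\cB$ is a Banach algebra that acts boundedly on $\cH$, and
\[
\nu^{1/2}\nm{|\p_t|^{1/2}(cf)}_{L^2_{t,y}H^{\pm6}}\ls\nm c_\cB\nm f_{\cV_\pm}.
\]
\item $\nm{fg}_{\cH^\sharp}\ls\mu^{-1}\nm f_{\cV_+^\sharp}\nm g_{\cH^\sharp}$.
\item The functional $w\mapsto\iiint fgw$ has norm at most
$C\mu^{-1}\nm f_{\cH^\sharp}\nm g_{\cH^\sharp}$ in $((\cV_-)^*)^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $H^6\cdot H^{\pm6}\subset H^{\pm6}$ throughout.

(1) The first two claims follow from the Leibniz rule. Next,
$\nm{|\p_t|^{1/2}f}^2=C\int_0^\infty\nm{\delta_sf}^2s^{-2}\,ds$, and
$\delta_s(cf)=c(\cdot+s)\delta_sf+f\delta_sc$. The first term is controlled by the
$L^\infty_{t,y}H^6$ norm of $c$. For the second, Hardy's inequality gives, for every $t$,
\[
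\int_0^\infty\nm{\delta_sc(t)}_{L^2_yH^6}^2\,s^{-2}\,ds\le4\nm{\p_tc}_\cH^2 ,
\]
and we have $\nm f_{L^2_tL^\infty_yH^{\pm6}}\le\nm f_{\cV_\pm}$.

(2) By Lemma \ref{besov}, $\cH^\sharp\subset L^{22}_tL^2_yH^6$. Since
$\frac1{22}+\frac5{11}=\frac12$,
\[
\nm{\delta_s(fg)}_\cH\ls\nm f_{L^\infty_{t,y}H^6}\nm{\delta_sg}_\cH
+\nm{\delta_sf}_{L^{11/5}_tL^\infty_yH^6}\nm g_{L^{22}_tL^2_yH^6}.
\]
Now apply Lemma \ref{embed}. The product $fg$ itself is estimated like the first term.

(3) In the same way,
\[
\Big|\iiint fgw\Big|\ls\nm f_\cH\nm g_{L^{22}_tL^2_yH^6}\nm w_{L^{11/5}_tL^\infty_yH^{-6}}
\ls\mu^{-1}\nm f_\cH\nm g_{\cH^\sharp}\nm w_{\cV_-}.
\]
In $\delta_s(fg)$, put the differenced factor in $\cH$.
\end{proof}

\section{Estimates for the Porous Medium Equation}

\subsection{Known Results}

For bounded, continuous, positive data, \eqref{PME} has a unique bounded solution. It is positive
and smooth for $t>0$ \cite{Va}. The next lemma is the interior H\"older estimate with a bounded
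source \cite{PV}; see also \cite{AMU}.

\begin{lemma}\label{holder}
There are $\alpha\in(0,1]$ and $C$, depending only on $d$, with the following property. If
$0<G\le1$ is $C^2$ in $x$ and $C^1$ in $t$, and $|\p_tG-\frac1{12}\Delta_xG^4|\le1$ on
$B_1\times(-1,0]$, then $|G(x,t)-G(0,0)|\le C(|x|+|t|^{1/2})^\alpha$ there.
\end{lemma}

\begin{lemma}\label{known}
Let $\beta=1/(3d+2)$. In (1) and (2), let $G\ge0$ solve \eqref{PME} with $G(0)\in L^1$ and
$\int G(0)=V$.
\begin{enumerate}
\item $\nm{G(t)}_{L^\infty}\le CV^{2\beta}t^{-d\beta}$ \cite[Chapter 9]{Va}.
\item $t^{d\beta}\nm{G(t)-\cS_V(t)}_{L^\infty}+\nm{G(t)-\cS_V(t)}_{L^1}\to0$ as $t\to\infty$
\cite{FK}, \cite[Theorem 18.1]{Va}.
\item A nonnegative continuous weak solution on $\R^d\times(0,\infty)$ is determined by its initial
trace \cite{DK}.
\end{enumerate}
\end{lemma}

\subsection{Barrier Estimates}

\begin{lemma}\label{cp}
Let $G_-$ and $G_+$ be a bounded nonnegative classical subsolution and supersolution of
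\eqref{PME}, either on $\R^d\times(0,T)$ or on $\{|x|>c(1+t)^\beta,\ 0<t<T\}$. If $G_-\le G_+$ on the
parabolic boundary, then $G_-\le G_+$.
\end{lemma}

\begin{proof}
Extend $f=(G_--G_+)_+$ and $g=(G_-^4-G_+^4)_+$ by zero. Kato's inequality gives
$\p_tf\le\frac1{12}\Delta_xg$, and $0\le g\le Cf$. Test with $e^{-\br x}$ and apply Gronwall's
inequality.
\end{proof}

\begin{lemma}\label{barrier}
Under the hypotheses of Theorem \ref{T1} or Theorem \ref{T2}, the bounds \eqref{hbar} hold.
\end{lemma}

\begin{proof}
For Theorem \ref{T1} this is the maximum principle. For Theorem \ref{T2}, scale $x$ by $L$ and $t$
by $L^2$, so that $L=1$ and $R\approx(1+t)^\beta+|x|$.

By the maximum principle and Lemma \ref{known}(1), $\bar h\le C_1(1+t)^{-d\beta}$ for some
$C_1\ge A$. On $\{|x|\ge N(1+t)^\beta\}$ consider
\[
G_+=C_1N^d\big(|x|^{-d}+N^{3d+2}(1+t)|x|^{-4d-2}\big)\le2C_1N^d|x|^{-d}.
\]
There $\p_tG_+=C_1N^{4d+2}|x|^{-4d-2}$, while $|\Delta_xG_+^4|\le CC_1^4N^{4d}|x|^{-4d-2}$. So $G_+$ is
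a supersolution for large $N$. It lies above $\bar h$ on the parabolic boundary, and the upper
bound follows.

For small $V'$ we have $\cS_{V'}(\cdot,1)\le h_0$. Comparison with $\cS_{V'}(\cdot,1+t)$ gives
$\bar h\ge c_1(1+t)^{-d\beta}$ for $|x|\le c_1(1+t)^\beta$. Outside this region,
$G_-=c_2|x|^{-d-\kappa}$ is a subsolution, because $G_-^4$ is subharmonic. For small $c_2$ it lies
below $\bar h$ on the parabolic boundary. This gives the lower bound.
\end{proof}

\end{document}
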